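\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts}

\newcommand{\srb}{\textsc{srb}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cu}{\chi_{\mathrm u}}
\newcommand{\cs}{\chi_{\mathrm s}}
\newcommand{\Eu}{E^{\mathrm u}}
\newcommand{\hf}{h_{\mathrm f}}
\newcommand{\dent}{\mathrm{h}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
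\title{\bf On the Dimension of Piecewise Hyperbolic\\ Attractors without Transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an ergodic \srb-measure of a non-invertible piecewise hyperbolic map of the plane with $C^\infty$ branches. We prove that the measure is absolutely continuous, or the map is invertible almost everywhere, or typical unstable manifolds meet only by coinciding. Outside the last case, the dimension of the measure is given by the Lyapunov exponents, and the measure has a density if the map expands area. No transversality condition is assumed.
\end{abstract}

\section{Introduction}

Pesin \cite{Pesin} constructed \srb-measures for piecewise hyperbolic maps, and Schmeling and Troubetzkoy \cite{ST} carried the theory over to maps whose branches have overlapping images. In the plane, with Lyapunov exponents $\cs<0<\cu$, the expected dimension of such a measure is
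\begin{equation}\label{formula}
 \min\Bigl\{2,\ 1-\frac{\cu}{\cs}\Bigr\},
\end{equation}
and a density is expected when $\cu+\cs>0$. The fat baker's transformations of Alexander and Yorke \cite{AY} show that both expectations can fail.

Most positive results rest on transversality. Falconer \cite{Falconer} and Simon \cite{Simon} found the dimension of the attractor for certain skew products, and Tsujii \cite{Tsujii} obtained a density for generic fat solenoidal attractors. Persson \cite{Persson} proved that \eqref{formula} bounds the dimension of a general piecewise hyperbolic attractor from below, under two assumptions: all unstable curves coming from different branches are uniformly transversal, and the multiplicity entropy is zero. More recent results under transversality or a related dispersion condition are in \cite{FHS,GPU}.

The closest result without transversality is due to Ren \cite{Ren}. For the maps $(x,y)\mapsto(bx \bmod 1,\ \gamma y+\phi(x))$ with $\phi$ real analytic, either the attractor is a graph or the \srb-measure has dimension \eqref{formula}. Li, Pan, Tong and Xu \cite{LPTX} prove a dimension formula for non-linear surface repellers under a non-integrability condition. Both papers use entropy growth arguments which go back to Hochman \cite{Hochman}.

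In this paper we remove both of Persson's assumptions for maps with $C^\infty$ branches, and determine what can go wrong. Both expectations above are correct unless typical unstable manifolds form a lamination, as they do for baker's transformations. So instead of asking that all unstable manifolds from different branches cross, it is enough that some typical unstable manifolds cross. It is also enough that those from different branches never share an arc; tangencies of infinite order are allowed. The map need not be a skew product, Markov or analytic. For maps that are only as smooth as in \cite{Persson}, we obtain the same conclusions from a weak form of transversality, with no assumption on the multiplicity entropy.

Several ideas are borrowed. Lemma~\ref{lem:direction} is a form of Alberti's observation \cite{Alberti} that a singular measure cannot be spread along two transversal families of curves; see also \cite{BO,Tsujii}. The coordinates of Lemma~\ref{lem:normal} are non-stationary normal forms \cite{GK}, used much as in \cite{TZ}. The plan of playing exponential separation against entropy growth is that of \cite{Hochman,HR}. In place of Hochman's inverse theorem we observe a matrix product through noise, and obtain an invariance property of the conditional law given the observations. This step is in the spirit of the exponential drift of Benoist and Quint \cite{BQ}. Smoothed entropies on groups appear in \cite{KK}, and entropy is used for the stability of filters in \cite{COC}.

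\section{Outline of the Paper}

Section~\ref{sec:maps} recalls the class of maps and the known facts that we use. Laminated measures are defined in Section~\ref{sec:lam}, and the results are stated in Section~\ref{sec:results}. Section~\ref{sec:example} treats an explicit family. Section~\ref{sec:first} contains the arguments that need no extra smoothness, and the main theorem is proved in Section~\ref{sec:proof}.

\section{Piecewise Hyperbolic Maps}\label{sec:maps}

Let $K\subset\R^2$ be open, bounded and connected, let $N$ be closed in $K$, and let $f\colon K\setminus N\to K$. Put $N^+=N\cup\partial K$, and let $K^+$ be the set of points whose forward orbit avoids $N^+$. We call $f$ \emph{piecewise hyperbolic} if it satisfies the following conditions, numbered as in \cite{Persson}.
\begin{itemize}
\item[(A2)] The second derivatives of $f$ and of its inverse branches grow at most like a negative power of the distance to $N^+$, respectively to its image.
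\item[(A4)] There are stable and unstable cone fields, at an angle bounded away from zero. The unstable cones are invariant and uniformly exponentially expanded under $df$, and the stable cones under $df^{-1}$.
\item[(A5)] $K\setminus N$ is a finite disjoint union of open sets $K_i$, and $f|_{K_i}$ is $C^2$ and extends to a $C^1$ diffeomorphism $f_i$ of a neighbourhood of $\overline K_i$ onto its image.
\item[(A6)] $N^+$ is a finite union of smooth curves, uniformly transversal to the unstable cones.
\item[(A7)] The cones are continuous on each $K_i$ and extend continuously to $\overline K_i$.
\item[(A8)] For some $q$, at most $L$ singularity curves of $f^q$ meet at a point, and the $q$th power of the least expansion of $df$ in the unstable cones exceeds $L+1$.
\end{itemize}
The maps $f_i$ are the \emph{branches} of $f$.

Let $\mu$ be an ergodic \srb-measure, carried by the ergodic component $\Lambda_1$ of the attractor. Let $\hat\mu$ be its lift to the space of complete orbits $\hat x=(x_j)_{j\in\Z}$. Each complete orbit has an unstable direction $\Eu(\hat x)$ at $x_0$, which depends on the past. We say that $f$ is \emph{invertible almost everywhere} if $x_{-1}$ is $\hat\mu$-almost everywhere a function of $x_0$. Two points are \emph{linked} if they are joined by a local stable manifold, that is, by a short arc on which all iterates of $f$ are continuous and contract exponentially.

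We use three known facts. The first two belong to the theory in \cite{Pesin,ST}.
\begin{itemize}
\item[(F1)] The measure $\hat\mu$ has entropy $\cu$ and is Bernoulli up to a finite period. Almost every orbit satisfies $\log d(x_j,N^+)=o(|j|)$ and has a local unstable manifold. This is a short open arc through $x_0$, whose points have backward orbits that visit the same sets $K_i$ as $\hat x$ and approach $\hat x$ exponentially. The conditional measures of $\hat\mu$ on these arcs are equivalent to arc length.
\item[(F2)] The map between two local unstable manifolds that takes a point to the point linked with it preserves sets of zero length.
\item[(F3)] Suppose that the branches are $C^\infty$. For a compact arc $\gamma$ in a local unstable manifold, the set $\{p\in\gamma: d(f^kp,N^+)\le\delta\}$ has length at most $C\delta$, with $C$ independent of $k\ge0$ and $\delta>0$.
\end{itemize}
Fact (F3) is the growth lemma that follows from (A6)--(A8); see \cite{Chernov}. Its proof follows the images of a single curve and does not use injectivity of $f$.

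\section{Laminated Measures}\label{sec:lam}

\begin{definition}
The measure $\mu$ is \emph{laminated} if there is a set of orbits of full $\hat\mu$-measure such that the local unstable manifolds of any two of them coincide in a neighbourhood of every common point in $K^+$.
\end{definition}

By (A6), only countably many points of an unstable manifold lie outside $K^+$. If two independently chosen local unstable manifolds cross in $K^+$ with positive probability, then $\mu$ is not laminated.

We also consider two conditions on pairs of orbits. They need only hold for orbits in a set of full measure.
\begin{itemize}
\item[(O)] If $x_0=x_0'$ and $x_{-1}\ne x_{-1}'$, then the local unstable manifolds of $\hat x$ and $\hat x'$ do not coincide near $x_0$.
\item[(T$_0$)] If $x_0=x_0'$ and $x_{-1}\ne x_{-1}'$, then $\Eu(\hat x)\ne\Eu(\hat x')$.
\end{itemize}
Condition (T) of \cite{Persson} is a uniform transversality between the images of any two curves that are tangent to the unstable cones and lie in different $K_i$. It implies (T$_0$), which implies (O).

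\section{Dimension of the Attractor}\label{sec:results}

\begin{theorem}\label{the:main}
Let $f$ be piecewise hyperbolic with $C^\infty$ branches, and let $\mu$ be an ergodic \srb-measure. Then $\mu$ is absolutely continuous with respect to Lebesgue measure, or $f$ is invertible almost everywhere, or $\mu$ is laminated.
\end{theorem}

\begin{corollary}\label{cor:main}
In the setting of Theorem~\ref{the:main}, suppose that $\mu$ is not laminated, or that {\rm(O)} holds. Then:
\begin{enumerate}
\item[\rm(i)] $\mu$ is exact dimensional and
\[
 \dim_{\mathrm H}\Lambda_1\ \ge\ \dim\mu=\min\Bigl\{2,\ 1-\frac{\cu}{\cs}\Bigr\};
\]
\item[\rm(ii)] $\mu$ is absolutely continuous if $\cu+\cs>0$;
\item[\rm(iii)] $f$ is invertible almost everywhere if and only if $\cu+\cs\le0$.
\end{enumerate}
\end{corollary}

The next result needs no additional smoothness. It contains the main theorem of \cite{Persson}.

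\begin{theorem}\label{the:trans}
If $f$ is piecewise hyperbolic and {\rm(T$_0$)} holds, then {\rm(i)--(iii)} hold.
\end{theorem}

\begin{remark}
The third alternative in Theorem~\ref{the:main} cannot be dropped. The fat baker's transformation with contraction $(\sqrt5-1)/2$ expands area, but its \srb-measure has dimension less than two \cite{AY}. Its unstable manifolds are parallel segments.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{the:main} uses finitely many derivatives, but their number depends on the hyperbolicity constants. We have not been able to decide whether that theorem holds for all maps with $C^2$ branches.
\end{remark}

\section{An Example}\label{sec:example}

Let $0<\lambda<1<\gamma$ and $\rho\ne0$. Suppose that $f$ is piecewise hyperbolic with the two branches
\[
 f_1(x,z)=(\lambda x+\rho z+c_1,\ \gamma z+c_2),\qquad
 f_2(x,z)=(\lambda x+c_3,\ \gamma z+c_4).
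\]
Maps of this form are treated in \cite{Persson} when $\lambda/\gamma<1/2$. The following theorem covers that range, and all but countably many other values of $\lambda/\gamma$.

\begin{theorem}\label{the:example}
Suppose that $\lambda/\gamma$ is not a root of a non-zero polynomial with coefficients in $\{-1,0,1\}$. Then every ergodic \srb-measure has dimension $\min\{2,\,1-\log\gamma/\log\lambda\}$, and is absolutely continuous if $\lambda\gamma>1$.
\end{theorem}

\begin{proof}
We use the notation of Section~\ref{sec:proof}. By Lemma~\ref{lem:dimension} and Proposition~\ref{pro:nondeg}, it suffices to exclude that $\mu$ is singular and degenerate. Suppose that it is. Here $V$ is the slope $dx/dz$ of $\Eu$, and
\[
 V(\sigma a)=sV(a)+\iota(a)\rho/\gamma,\qquad s=\lambda/\gamma,
\]
where $\iota$ is the indicator function of $K_1$. In case (b) of Lemma~\ref{lem:flat}, the number $Q_a'(Y(a))$ is divided by $\gamma$ at each step, so it vanishes by recurrence and $Q_a$ is constant. Thus in both cases $V$ is a function of the future.

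A typical point $(x,z)$ has the same future as $(r,z)$ for some rational $r$. So $V=F_r(z)$ for one of countably many Borel functions $F_r$. Since $V$ is constant on unstable manifolds, (F1) shows that its typical values are taken by some $F_r$ on a set of positive length. There are only countably many such values, so $p=\PP(V=v)>0$ for some $v$.

By the ergodic theorem, the event $V(a)=V(\sigma^na)=v$ has probability at least $p^2/2$ for infinitely many $n$. On this event $\sum_{k<n}s^{n-1-k}\iota(\sigma^ka)$ has a fixed value, which by assumption determines the first $n$ branches. Then $x_0$ lies in a fixed horizontal strip of height $O(\gamma^{-n})$. The measure of such strips tends to zero uniformly, by (F1). This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{the:trans}}\label{sec:first}

We write $\chi=|\cs|$. The letter $C$ denotes constants that may change from line to line.

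\subsection{Coding of the system}

Intersect the sets $K_i$ with the open squares of a fine grid, and let $\mathcal P$ be the resulting partition. After a generic translation of the grid, the $\delta$-neighbourhood of the grid lines has measure $O(\delta)$. With (F1) this gives, almost surely,
\begin{equation}\label{slow}
 \log d(x_j,\partial\mathcal P)=o(|j|).
\end{equation}
Let $\Sigma\subset\mathcal P^{\Z}$ be the closure of the set of itineraries of complete orbits, and let $\sigma$ be the shift. For $a\in\Sigma$ there are points $x_j(a)\in\overline{a_j}$ with $x_{j+1}=f_{a_j}(x_j)$, where $f_{a_j}$ is the branch used on $a_j$. By (A4) these orbits are uniformly hyperbolic.

The Hadamard--Perron theorem, applied to the sequence $f_{a_j}$, gives a \emph{stable curve} and an \emph{unstable curve} through $x_0(a)$. Their size does not depend on $a$ or on the grid, and they depend continuously on $a$ in the $C^1$ topology. They may cross $N$, and we take the local manifolds inside them. If the grid is fine enough, sequences with the same \emph{future} $(a_j)_{j\ge0}$ give points on one stable curve, and similarly for the past. In particular $a$ determines its orbit. We write $\PP$ for $\hat\mu$ regarded as a measure on $\Sigma$. Put
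\[
 \hf=H(a_{-1}\mid x_0).
\]
Then $f$ is invertible almost everywhere if and only if $\hf=0$.

\subsection{Singular measures}

The absolutely continuous part of $\mu$ is invariant. By ergodicity, $\mu$ is either absolutely continuous or singular.

\begin{lemma}\label{lem:direction}
If $\mu$ is singular, then $\Eu$ is almost everywhere a function of $x_0$.
\end{lemma}

\begin{proof}
Otherwise there are disjoint closed intervals of directions $J_1,J_2$ such that the projections $\mu_i$ of $\hat\mu|_{\{\Eu\in J_i\}}$ to the plane are not mutually singular. This remains true if we discard the orbits at which the conditional density in (F1) exceeds a large constant. Then $\mu_i$ is bounded by a multiple of an average of length measures on unstable curves, restricted to the points where the tangent is in $J_i$.

Each unstable curve is a union of boundedly many arcs on which the tangent varies by less than a quarter of the distance between $J_1$ and $J_2$. For two such arcs with a tangent in $J_1$ and $J_2$ respectively, the map $(p,q)\mapsto p-q$ is uniformly bi-Lipschitz. Hence $(\mu_1\times\mu_2)\{|p-q|<\delta\}\le C\delta^2$. The non-zero measure $\nu=\min(\mu_1,\mu_2)$ therefore satisfies $\int\nu(B(p,\delta))\,d\nu(p)\le C\delta^2$. By Fatou's lemma it has finite lower density almost everywhere, so it is absolutely continuous. This contradicts $\nu\le\mu$.
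\end{proof}

\subsection{Computing the dimension}

The relation between invertibility and dimension is due to Schmeling and Troubetzkoy \cite{ST}. We include a proof of the form that we need.

\begin{lemma}\label{lem:dimension}
If $\mu$ is absolutely continuous, or if $\hf=0$, then {\rm(i)--(iii)} hold.
\end{lemma}

\begin{proof}
Suppose that $\mu$ has a density $\varphi$. The conditional probability of the preimage $x$ of $f(x)$ is $\varphi(x)/(\varphi(fx)|\det d_xf|)$. An integrable coboundary has integral zero, so $\hf=\cu+\cs$. In particular $\cu+\cs\ge0$, and (i)--(iii) follow.

Suppose that $\hf=0$. It suffices to show that the local dimension is $1+\cu/\chi$ almost everywhere, for this also forces $\cu\le\chi$. Given $r$, let $n$ and $m$ be the integer parts of $|\log r|/\chi$ and $|\log r|/\cu$. By the Shannon--McMillan--Breiman theorem, a typical cylinder $[a_{-n},\dots,a_m]$ has measure $r^{1+\cu/\chi+o(1)}$. By the ergodic theorem and the continuity of the derivatives, its image in the plane has diameter at most $r^{1+o(1)}$. This gives the upper bound.

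Fix $\eps>0$. Both $a_{-1}$ and $a_0$ are functions of $x_0$. By Lusin's theorem there are a set $E$ with $\mu(E)>1-\eps$ and an arbitrarily small $\delta>0$ such that these symbols agree at any two points of $E$ closer than $\delta$. Let $\Gamma$ be a set of measure greater than $1-\eps$ on which the limits above, and the forward and backward frequencies of visits to $E$, converge uniformly.

Let $\delta$ and then $r$ be small, and consider the sequences in $\Gamma$ with $x_0$ in a given ball of radius $r$. If two of them agree in the places $-j,\dots,-1$, with $j\le(1-\eps)n$, then their points $x_{-j}$ are closer than $\delta$. The same holds forwards for $j\le(1-\eps)m$. Hence the word in these places is determined by the times $j$ with $x_j\notin E$ and the symbols $a_{j-1},a_j$ at those times. So there are at most $r^{-\eps'}$ words, where $\eps'\to0$ as $\eps\to0$. The projection of $\PP|_\Gamma$ thus gives the ball measure at most $r^{1+\cu/\chi-\eps''}$, with $\eps''\to0$. The Besicovitch density theorem transfers this bound to the local dimension of $\mu$ on a set of measure at least $1-\eps$.
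\end{proof}

If $\mu$ is singular and (T$_0$) holds, then $\hf=0$ by Lemma~\ref{lem:direction}. So Theorem~\ref{the:trans} follows from Lemma~\ref{lem:dimension}. If $\mu$ is laminated and (O) holds, then clearly $\hf=0$. So Corollary~\ref{cor:main} follows from Theorem~\ref{the:main} and Lemma~\ref{lem:dimension}.

\section{Proof of Theorem \ref{the:main}}\label{sec:proof}

From now on the branches are $C^\infty$ and $\mu$ is singular. Stable and unstable curves then have uniformly bounded derivatives of every order. Fix $\vartheta<1$ such that stable curves contract forwards, and unstable curves backwards, by $C\vartheta^n$ in $n$ steps. Let $B\ge e$ bound the norms of $df_i$ and $df_i^{-1}$. Fix an integer $D\ge2$ with
\[
 \vartheta^{D-1}\le B^{-10}.
\]

\subsection{Coordinates along stable curves}

\begin{lemma}\label{lem:normal}
There are stable arcs $L_a$, parametrisations $\Phi_a\colon I_a\to L_a$ and vector fields $\nn_a$ along $L_a$, all depending measurably on the future of $a$ alone, with the following properties. The frames $(\ee_a,\nn_a)$, where $\ee_a=d\Phi_a/dy$, are uniformly non-degenerate and have uniformly bounded derivatives of every order. For a fixed interval $I=[-r_0,r_0]$ we have $2I\subset I_a$ and $x_0(a)\in\Phi_a(I/2)$. Finally,
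\begin{equation}\label{normal}
 f_{a_0}\Phi_a(y)=\Phi_{\sigma a}(\lambda_ay+t_a),\qquad
 df_{a_0}\,\nn_a=b_a\nn_{\sigma a}+q_a(y)\,\ee_{\sigma a},
\end{equation}
where $\lambda_a,t_a,b_a$ are constants and $q_a$ is a polynomial of degree less than $D$.
\end{lemma}

\begin{proof}
For each future choose measurably a point $o_a$ with that future. Let $L_a$ be the arc of its stable curve centred at $o_a$, of a fixed small length in an adapted metric. If the grid is fine, then $f_{a_0}L_a\subset L_{\sigma a}$, and $x_0(a)$ is as close to $o_a$ as required.

Let $\alpha$ be the multiplier of $df$ with respect to the unit tangent fields. Multiply the unit tangent at $p\in L_a$ by $\prod_{j\ge0}\alpha(f^jo_a)/\alpha(f^jp)$, where the iterates use the branches of $a$. The product converges uniformly with all derivatives, and the new field $\ee_a$ has a constant multiplier $\lambda_a$. Let $\Phi_a$ be its integral curve with $\Phi_a(0)=o_a$. The same construction for the unit normal, modulo the tangent, makes $b_a$ constant. This gives \eqref{normal} with a smooth function $q_a$.

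Replacing $\nn_a$ by $\nn_a+u_a\ee_a$ adds $\lambda_au_a(y)-b_au_{\sigma a}(\lambda_ay+t_a)$ to $q_a$. So we need
\[
 u_a^{(D)}(y)=-q_a^{(D)}(y)/\lambda_a+b_a\lambda_a^{D-1}u_{\sigma a}^{(D)}(\lambda_ay+t_a).
\]
Iteration gives a series that converges uniformly with all derivatives, since $B\vartheta^{D-1}<1$. Integrate it $D$ times from $0$.
\end{proof}

Give the line spanned by $\nn_a+v\ee_a$ at $\Phi_a(y)$ the coordinates $(y,v)$. Let $G$ be the Lie group of maps
\[
 g(y,v)=(\lambda y+t,\ \kappa v+P(y)),\qquad \lambda\kappa\ne0,\quad \deg P<D .
\]
We write $\lambda(g)$ and $\kappa(g)$ for the multipliers, and $\bar g(y)=\lambda y+t$. By \eqref{normal}, $df$ acts on lines as an element $g_a$ of a compact subset of $G$, with $\kappa(g_a)=\lambda_a/b_a$. The means of $\log|\lambda_a|$ and $\log|b_a|$ are $-\chi$ and $\cu$.

Let $Z(a)=(Y(a),V(a))$ be the coordinates of $\Eu(a)$. Then $Z$ is bounded and $Z(\sigma a)=g_aZ(a)$. Indices will now increase into the past:
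\begin{gather*}
 \F_k=\sigma(a_j:j\ge-k),\qquad W_n=(a_{-n},\dots,a_{-1}),\\
 Z_k=(Y_k,V_k)=Z(\sigma^{-k}a),\qquad g_k=g_{\sigma^{-k}a},\qquad G_n=g_1\cdots g_n .
\end{gather*}
Thus $G_n$ is $\F_n$-measurable and $Z_0=G_nZ_n$. Since the derivatives are triangular and products of the $b_a$ grow exponentially,
\begin{equation}\label{lip}
 G_n \text{ has Lipschitz constant } O(|\lambda(G_n)|) \text{ on each bounded set.}
\end{equation}
The point $x_0$ carries the same information as $\F_0$ and $Y_0$. By Lemma~\ref{lem:direction},
\begin{equation}\label{graph}
 V_0 \text{ is measurable with respect to } \F_0\vee\sigma(Y_0).
\end{equation}

Let $\theta_a$ be the conditional law of $Z_0$ given $\F_0$. Let $\QQ$ be the space of polynomials $\Psi=Q_1(y)v-Q_0(y)$ with $\deg Q_1\le D$ and $\deg Q_0\le2D$, with some norm. It is invariant under composition with $G$. We call $\mu$ \emph{non-degenerate} if, for almost every $a$, we have $\theta_a\{\Psi=0\}=0$ for all non-zero $\Psi\in\QQ$. Otherwise $\mu$ is \emph{degenerate}. Theorem~\ref{the:main} is the sum of the next two statements.

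\begin{proposition}\label{pro:deg}
If $\mu$ is singular and degenerate, then it is laminated.
\end{proposition}

\begin{proposition}\label{pro:nondeg}
If $\mu$ is singular and non-degenerate, then $\hf=0$.
\end{proposition}

\subsection{The degenerate case}

\begin{lemma}\label{lem:flat}
If $\mu$ is singular and degenerate, then one of the following holds almost surely.
\begin{enumerate}
\item[\rm(a)] $Z$ is a function of the future.
\item[\rm(b)] $Y$ has no atoms under $\theta_a$, and $V=Q_a(Y)$ for a polynomial $Q_a$ of degree less than $D$ that depends only on the future. Moreover $g_a$ maps the graph of $Q_a$ to that of $Q_{\sigma a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m(a)$ be the maximum of $\theta_a\{\Psi=0\}$ over non-zero $\Psi\in\QQ$; it exists by compactness. For a fixed future and a fixed $\Psi$, martingale convergence gives
\[
 m(\sigma^{-n}a)\ge\theta_{\sigma^{-n}a}\{\Psi\circ G_n=0\}=\PP(\Psi(Z_0)=0\mid\F_n)\to1
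\]
on the event $\Psi(Z_0)=0$. So $m\circ\sigma^{-n}\to1$ with positive probability, and $m=1$ by ergodicity. The same argument with the functions $y-t$ shows that $Y$ either has no atoms or is a function of the future. The latter gives (a), by \eqref{graph}.

If $Y$ has no atoms, then $\theta_a$ is carried by the graph of a unique rational function $Q_a$. The graphs are equivariant, since $(g_a)_*\theta_a\ll\theta_{\sigma a}$. So $Q_a^{(D)}(Y(a))$ is multiplied by $1/(b_a\lambda_a^{D-1})$ at each step. These factors expand uniformly, so $Q_a^{(D)}(Y(a))=0$ by recurrence. As there are no atoms, $Q_a^{(D)}=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:deg}]
Let $X$ be an invariant set of full measure on which \eqref{slow} and Lemma~\ref{lem:flat} hold. Call the local unstable manifold of $a\in X$ \emph{typical} if almost every point on it, with its backward orbit, defines a sequence in $X$. Almost all are typical, by (F1).

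In case (b), the graph of $Q_a$ is a line field $\mathcal E_a$ along $L_a$. Suppose that $a,a'\in X$ give linked points. By \eqref{slow}, $\sigma^ka$ and $\sigma^ka'$ have the same future for large $k$. Pulling back, we find in case (a) that the points and their unstable directions coincide. In case (b) we find that $\Eu(a')$ is given by $\mathcal E_a$, if $x_0(a')\in L_a$.

For a compact arc $\gamma$ in a typical manifold, put
\[
 E(\rho)=\{p\in\gamma: d(f^kp,N^+)\le C_1\vartheta^k\rho\ \text{ for some }k\ge0\}.
\]
We choose $C_1$ so large that a point outside $E(\rho)$ is linked to all points within distance $\rho$ on its stable curve.

\emph{Claim.} In case (b), for almost every $a$ there are $C_2$ and $\rho_i\to0$ with the following property. Let $\gamma$ be a compact arc in the local unstable manifold of $a$, and let $i$ be large. For almost every $p\in\gamma\setminus E(\rho_i)$, the line field along the stable curve of $p$ is $C_2$-Lipschitz within distance $\rho_i$ of $p$.

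To prove this, fix a large constant $C_3$. For $\delta,\delta'>0$ let $\Gamma$ be the set of sequences such that
\begin{itemize}
\item $d(x_j,N^+)\ge\delta\vartheta^{j/2}$ for all $j\ge0$;
\item there are $D$ typical manifolds that cross $L_a$ at $\delta'$-separated points within distance $\delta/C_3$ of $x_0$, and extend a distance $\delta'$ on both sides.
\end{itemize}
Since $Y$ has no atoms, $\Gamma$ has positive measure for suitable $\delta,\delta'<1$. Let $n_i$ be the times with $\sigma^{-n_i}a\in\Gamma$. Put $\rho_i=c_0|\lambda(G_{n_i})|$, where $c_0$ is a small constant, fixed before $C_3$.

Let $n=n_i$ be large, and let $p_{-k}$ denote the preimages of $p\in\gamma\setminus E(\rho_i)$. The stable curve of $p_{-n}$ is close to that of $x_{-n}$, uniformly in $p$. So it crosses the $D$ manifolds at uniformly separated points $z$, within distance $2\delta/C_3$ of $p_{-n}$. We check that these points are linked to $p_{-n}$. The $j$th image of the arc from $p_{-n}$ to $z$ has length at most $C\vartheta^j\delta/C_3$. By \eqref{slow} there is $k_0$, depending only on $a$, such that
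\[
 d(p_{j-n},N^+)\ge\tfrac12d(x_{j-n},N^+)\ge\tfrac12\delta\vartheta^{j/2}\qquad(0\le j\le n-k_0).
\]
So the arc is not cut at these times. It is not cut for $n-k_0<j<n$, since the first $k_0$ preimages of $\gamma$ are compact and avoid $N^+$. At time $n$ its length is at most $\rho_i$, by bounded distortion, and it is never cut afterwards since $p\notin E(\rho_i)$.

By (F2), for almost every such $p$ the points $z$ define sequences in $X$. So the polynomial belonging to $p_{-n}$ is bounded at $D$ separated points, and hence has bounded coefficients. Equivariance gives $Q_{\sigma a}'(\bar g_ay)=Q_a'(y)/b_a+O(1)$. Thus the derivative stays bounded on the forward images of the stable arc of $p_{-n}$. The $n$th image contains the $\rho_i$-neighbourhood of $p$ in its stable curve, and the claim follows. In case (a) we let $\rho_i\to0$ be arbitrary.

Now let two typical manifolds, for which the claim holds, meet at $p_0\in K^+$. Take coordinates with $p_0$ at the origin and its stable direction vertical. Near $p_0$ the manifolds are graphs of functions $\varphi_1,\varphi_2$. Let $\gamma$ be a compact neighbourhood of $p_0$ in the first. If the functions do not coincide near $0$, then for large $i$ there is a point $s_i$ nearest to $0$ with $|\varphi_1-\varphi_2|(s_i)=\rho_i/2$, and $s_i\to0$.

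Let $s$ lie between $0$ and $s_i$, with $p=(s,\varphi_1(s))\notin E(\rho_i)$. The stable curve of $p$ is almost vertical, so it meets the second manifold within distance $\rho_i$, at a point linked to $p$. By (F2), the claim and the bound on the curvature, $|\varphi_1'(s)-\varphi_2'(s)|\le C\rho_i$ for almost every such $s$. This also holds in case (a).

The remaining $s$ form a set of length $o(\rho_i)$. Indeed, fix $k_1$. For large $i$ the times $k\le k_1$ contribute nothing to $E(\rho_i)$ near $p_0$, since $p_0\in K^+$. By (F3) the later times contribute at most $C\vartheta^{k_1}\rho_i$. Integrating, we get $\rho_i/2\le C\rho_i|s_i|+o(\rho_i)$, which is impossible.
\end{proof}

\subsection{Two consequences of non-degeneracy}

In the rest of the paper $\mu$ is singular and non-degenerate. In particular $Y$ has no atoms under $\theta_a$. We use two standard entropy estimates.

The first is Fano's inequality. Suppose that, given a $\sigma$-algebra $\mathcal B$, a variable has at most $M_0$ possible values, and that outside an event of probability $\eps$ it lies in a $\mathcal B$-measurable list of $M_1$ values. Then its entropy given $\mathcal B$ is at most $\log2+\log M_1+\eps\log M_0$. The second is that
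\begin{equation}\label{subadd}
 I(W;X^1,\dots,X^J\mid\mathcal B)\le\sum_i I(W;X^i\mid\mathcal B)
\end{equation}
if the $X^i$ are conditionally independent given $W$ and $\mathcal B$. Here $I(\,\cdot\,;\,\cdot\mid\cdot\,)$ is conditional mutual information.

\begin{lemma}\label{lem:frostman}
There is $c>0$ such that, for almost every $a$ and every non-constant $\Psi\in\QQ$, the measure $\Psi_*\theta_a$ vanishes on all sets of Hausdorff dimension less than $c$.
\end{lemma}

\begin{proof}
By compactness, for some $\delta>0$ there is a set $\Gamma$ of futures, of positive measure, on which $\theta_a\{|\Psi|\le3\delta\norm\Psi\}\le\frac12$ for all $\Psi\ne0$. By \eqref{lip} there is $m$ such that $Z_k^*=g_{k+1}\cdots g_{k+m}(0)$ satisfies $|\Psi(Z_k^*)-\Psi(Z_k)|\le\delta\norm\Psi$ for all $\Psi$.

The polynomial $\Psi_k=\Psi\circ G_k$ has norm at least $e^{-C_1k}\norm\Psi$, for some $C_1>0$. So $|\Psi(Z_0)|\le\delta e^{-C_1n}\norm\Psi$ implies
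\[
 |\Psi_k(Z_k^*)|\le2\delta\norm{\Psi_k}\qquad\text{for all }k\le n.
\]
The $k$th of these events is $\F_{k+m}$-measurable. Its probability given $\F_k$ is at most $\frac12$ if $\sigma^{-k}a\in\Gamma$. Go through the visits to $\Gamma$, waiting $m$ steps after each one used. For some $c_1>0$, almost every sequence has at least $c_1n$ such visits up to time $n$, for all $n\ge n_0(a)$. Hence
\[
 \PP\bigl(n_0\le n,\ |\Psi(Z_0)|\le\delta e^{-C_1n}\norm\Psi\bigm|\F_0\bigr)\le2^{-c_1n}.
\]
Apply this to $\Psi-s$, $s\in\R$, whose norm is bounded below. The mass distribution principle gives the lemma with $c=c_1\log2/C_1$.
\end{proof}

The next lemma replaces the exponential separation condition of \cite{Hochman}.

\begin{lemma}\label{lem:separation}
There are integers $J$ and $C_0$ with the following property. Let $a^1,\dots,a^J$ be copies of $a$ that are conditionally independent given $\F_n$. Suppose that $\mathcal D_n\supset\F_0$ determines the symbols $a^i_j$ for $-C_0n\le j<-n$, and numbers $\hat y_i$ such that
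\begin{equation}\label{approx}
 \max_i|\hat y_i-Y(a^i)|\le e^{-C_0n}
\end{equation}
with probability tending to one. Then $H(W_n\mid\mathcal D_n)=o(n)$.
\end{lemma}

\begin{proof}
Let $J=\dim\QQ$. The sequences $\sigma^{-n}a^i$ have a common future, with parametrisation $\Phi$ and frame $(\ee,\nn)$. Put $(y_i,v_i)=Z_n(a^i)$ and $p_i=\Phi(y_i)$. Call the configuration \emph{good} if \eqref{approx} holds and
\begin{gather}
 |y_1-y_2|\ge\delta,\qquad \max_i|\Psi(y_i,v_i)|\ge\delta\norm\Psi\quad(\Psi\in\QQ),\label{good1}\\
 d(f^jp_1,\partial\mathcal P)\ge\delta e^{-j}\quad(j\ge0).\label{good2}
\end{gather}
By non-degeneracy, almost surely each new point lowers the dimension of the space of $\Psi$ that vanish at the previous ones. Together with \eqref{slow}, this shows that \eqref{good1} and \eqref{good2} hold with a probability that is independent of $n$ and tends to one as $\delta\to0$. By Fano's inequality it suffices to bound, in terms of $\delta$, the number of words $W_n$ in good configurations with given data.

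By the Arzel\`a--Ascoli theorem, the configurations fall into boundedly many classes in which $\Phi|_{2I}$ and the $y_i$ vary by at most $\eps_0$. We show that $W_n$ is constant in each class if $\eps_0$ is small and $n$ is large. Take two good configurations in one class with the same data, and mark the second by a tilde.

Let $\tau=e^{-C_1n}$, where $C_1$ can be made as large as we like by the choice of $C_0$. By \eqref{approx}, the affine map $A=\tilde{\bar G}_n^{-1}\bar G_n$ satisfies $|Ay_i-\tilde y_i|\le\tau$. By \eqref{good1} it is close to the identity. On $I$ put
\[
 u(y)=\tilde\Phi(Ay)-\Phi(y)=w(y)\ee(y)+s(y)\nn(y),\qquad \eps=\sup_I|u| .
\]
Then $\eps\le C(\eps_0+\tau)/\delta$ and $\tilde p_i-p_i=u(y_i)+O(\tau)$. The pasts of $p_i$ and $\tilde p_i$ agree for $(C_0-1)n$ steps, so $\tilde p_i$ is within $\tau$ of the unstable curve of $p_i$. This curve has bounded curvature, whence
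\begin{equation}\label{tangent}
 w(y_i)-v_is(y_i)=O(\eps^2+\tau).
\end{equation}
If $\eps\le\sqrt\tau$ and $C_1$ is large, then \eqref{good2} shows that $p_1$ and $\tilde p_1$ have the same itinerary for $n$ steps. Thus $W_n=\tilde W_n$.

Suppose instead that $\tau<\eps^2$. Let $k$ be the largest integer with $B^k\le\eps^{-1/6}$. By \eqref{good2}, $p_1$ and $\tilde p_1$ have the same itinerary for $k$ steps. Let $F$ be the composition of these $k$ branches. Its second derivative is $O(B^{2k})$, so
\[
 u_k(y):=F\tilde\Phi(Ay)-F\Phi(y)=d_{\Phi(y)}F\,u(y)+O(\eps^{5/3}).
\]
By \eqref{normal}, each of $F\Phi(y)$, $F\tilde\Phi(Ay)$ and the frame at $F\Phi(y)$ is a uniformly smooth function of an affine function of $y$ with slope $O(\vartheta^k)$. So the components of $u_k$ in this frame are polynomials of degree less than $D$, up to an error $O(\vartheta^{kD})=O(\eps^{5/3})$.

In the frames, $(dF)^{-1}$ is triangular, with constant diagonal and a polynomial of degree less than $D$ off the diagonal. Its norm is $O(\eps^{-1/6})$. Hence $s=Q_1+O(\eps^{3/2})$ and $w=Q_0+O(\eps^{3/2})$ on $I$, where $\Psi=Q_1v-Q_0\in\QQ$. Then $\norm\Psi\ge\eps/C$, while $\Psi(y_i,v_i)=O(\eps^{3/2})$ for all $i$ by \eqref{tangent}. This contradicts \eqref{good1} if $\eps_0$ is small.
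\end{proof}

\subsection{Entropy in the group}

Fix a left-invariant Riemannian metric on $G$. Extend it to a left-invariant distance $d$ between the four components, by joining $g$ to $gs$ with an edge of length one for each reflection $s(y,v)=(\pm y,\pm v)$. Let $[g]$ be the cell of $g$ in the Voronoi partition of a maximal $\frac12$-separated set. A ball of radius $r$ meets at most $e^{C(1+r)}$ cells. Put
\[
 \beta=\cu-\hf .
\]

\begin{lemma}\label{lem:cells}
We have $\beta\le\chi$. For every $\eps>0$ and all large $\ell$,
\[
 \limsup_{n\to\infty}\frac1{n\ell}H\bigl([G_\ell],[G_{2\ell}],\dots,[G_{n\ell}]\bigm|\F_0\bigr)\le\beta+\eps .
\]
\end{lemma}

\begin{proof}
By the chain rule, the bound follows from $H([G_n]\mid\F_0)\le n\beta+o(n)$, together with $H([G_k]\mid[G_{k+\ell}])=o(\ell)$ uniformly in $k$.

\emph{Step 1.} Stationarity gives $H(W_n\mid\F_0)=n\cu$ and $H(W_n\mid\F_0,Y_0)=n\hf$. Let $U_n$ be $\bar G_n(0)$ rounded to a multiple of $e^{-n\chi}$. It is $\F_n$-measurable, takes $O(e^{n\chi})$ values, and satisfies $|U_n-Y_0|\le e^{-n\chi+o(n)}$. So $H(U_n\mid Y_0)=o(n)$ by Fano's inequality.

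For $k\le(1-\eps)n$, the difference $\bar G_k^{-1}U_n-Y_k$ tends to zero uniformly. Choose a finite partition of the line into intervals such that replacing $Y_0$ by its interval increases $H(a_{-1}\mid\F_0,Y_0)$ by less than $\eps$. The interval of $Y_k$ can be guessed from $\F_k$ and $U_n$ with probability tending to one. Hence $H(a_{-k-1}\mid\F_k,U_n)\le\hf+2\eps$ for large $n$. Summing over $k$ gives $H(W_n\mid\F_0,U_n)\le n\hf+o(n)$. On the other hand $H(W_n\mid\F_0,U_n,Y_0)\ge n\hf-H(U_n\mid Y_0)$. It follows that
\[
 H(U_n\mid\F_0)=n\beta+o(n),\qquad I(W_n;Y_0\mid\F_0,U_n)=o(n).
\]
The first relation gives $\beta\le\chi$. By \eqref{graph}, the second remains true with $Z_0$ in place of $Y_0$.

\emph{Step 2.} Let $Z^1,\dots,Z^D$ be copies of $Z_0$ that are conditionally independent given $\F_n$. By \eqref{subadd} and Step~1,
\[
 H([G_n]\mid\F_0)\le n\beta+o(n)+H([G_n]\mid\F_0,Z^1,\dots,Z^D).
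\]
The points $G_n^{-1}Z^i$ are bounded. Their first coordinates are $\delta$-separated with a probability that is independent of $n$ and tends to one as $\delta\to0$. By polynomial interpolation, the elements of $G$ that map one such tuple to another, and have $|\log|\kappa||\le1$, form a bounded set. So on this event the $Z^i$ and the integer part of $\log|\kappa(G_n)|$ confine $G_n$ to boundedly many cells. The integer part has $O(n)$ values. By Fano's inequality the last entropy is $o(n)$.

\emph{Step 3.} Let $Q_i$ be the polynomial whose graph is the image of $\{v=0\}$ under $G_i$. Then $Q_0=0$ and $Q_{i+1}=Q_i+\kappa(G_i)\,P_{i+1}\circ\bar G_{i+1}^{-1}$, where $P_{i+1}$ is the polynomial of $g_{i+1}$. The numbers $c_{i,j}=|\kappa(G_i)\lambda(G_i)^{-j}|$ grow with $i$ at the exponential rate
\[
 e_j=(j-1)\chi-\cu,\qquad 0\le j<D.
\]
Let $G^*$ be the centre of the cell $[G_{k+\ell}]$, let $Q^*$ be its polynomial in the same sense, and put $t^*=\bar G^*(0)$. The points $\bar G_i^{-1}t^*$ are bounded for $i\le k+\ell$. Hence
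\[
 |(Q_{i+1}-Q_i)^{(j)}(t^*)|\le Cc_{i,j}\quad(i<k+\ell),\qquad
 |(Q^*-Q_{k+\ell})^{(j)}(t^*)|\le Cc_{k+\ell,j}.
\]
Let $\ell$ be large. By the ergodic theorem and stationarity, outside an event of probability $\eps$ we have, for every $k$ separately,
\begin{align*}
 |(Q_k-Q^*)^{(j)}(t^*)|&\le C\sum_{i=k}^{k+\ell}c_{i,j}\le e^{\eps\ell}c_{k,j}&&\text{if }e_j\le0,\\
 |Q_k^{(j)}(t^*)|&\le C\sum_{i<k}c_{i,j}\le e^{\eps\ell}c_{k,j}&&\text{if }e_j>0.
\end{align*}
Define $\hat G\in G$ as follows. Its translation part is $t^*$. It maps $\{v=0\}$ to the graph of the Taylor polynomial of $Q^*$ at $t^*$ formed by the orders $j$ with $e_j\le0$. Its multipliers are those of $G_k$, rounded to $\pm e^{\Z}$. Given $[G_{k+\ell}]$, there are $O(\ell^2)$ possibilities for $\hat G$.

By the estimates above, $\hat G^{-1}G_k$ has bounded $\lambda^{\pm1}$, $\kappa^{\pm1}$ and $t$, and its polynomial has coefficients $O(e^{\eps\ell})$. Conjugating by a vertical dilation, we see that $d(\hat G,G_k)\le C\eps\ell$. In any case $d(G_k,G_{k+\ell})\le C\ell$. Fano's inequality gives $H([G_k]\mid[G_{k+\ell}])\le C\eps\ell$.
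\end{proof}

\subsection{Noisy observations}

Fix $0<\eps<c\chi$, with $c$ from Lemma~\ref{lem:frostman}. Let $\ell$ be large and such that $\sigma^\ell$ is ergodic, which is possible by (F1). \emph{From now on indices count blocks of $\ell$ symbols.} Thus $\F_k,W_k,Z_k,G_k$ denote the former $\F_{k\ell},W_{k\ell},Z_{k\ell},G_{k\ell}$. We let $\alpha_k$ be the block of symbols that is added in passing from $\F_{k-1}$ to $\F_k$, and $g_k$ the product over that block.

Let $\xi_k$, $k\in\Z$, be independent of each other and of $a$. Each has a density $\psi$ with respect to left Haar measure, proportional to $e^{-Md(1,\cdot)}$ on the identity component $G^0$ and zero elsewhere. The constant $M$ does not depend on $\ell$ and is so large that $d(1,\xi_k)$ is integrable. The shift on the pairs $\omega=(a,\xi)$ is ergodic. Note that
\begin{equation}\label{loglip}
 \psi(gu)\le e^{Md(1,u)}\psi(g)\qquad(g\in G,\ u\in G^0).
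\end{equation}
The \emph{observations} are
\[
 \Delta_k=\xi_{k-1}^{-1}g_k\xi_k,\qquad\text{so that}\qquad \xi_0\Delta_1\cdots\Delta_n=G_n\xi_n .
\]
For $m\le k$ define
\[
 \SSS_m=\F_m\vee\sigma(\xi_j:j\le m),\qquad
 \OO_{m,k}=\SSS_m\vee\sigma(\Delta_j:j\le k),\qquad
 \OO_k=\bigcap_{m\le k}\OO_{m,k}.
\]
The $\sigma$-algebras $\OO_{m,k}$ decrease as $m\to-\infty$.

Write $\dent$ for differential entropy with respect to left Haar measure, and put $\dent_0=\dent(\xi_0)$. Given $a$ and $\SSS_{k-1}$, the variable $\Delta_k$ is a left translate of $\xi_k$ and has entropy $\dent_0$. Also $\dent(\Delta_k)<\infty$, since $d(1,\Delta_k)$ is integrable. So all mutual informations below are finite. By martingale convergence they are continuous along monotone sequences of $\sigma$-algebras \cite{Pinsker}. Put
\[
 \II=\lim_{m\to-\infty}\dent(\Delta_1\mid\OO_{m,0})-\dent_0 .
\]
The chain rule and stationarity give
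\begin{align}
 \dent(\Delta_1,\dots,\Delta_n\mid\OO_0)&=n(\dent_0+\II),\label{rate1}\\
 I(W_n;\Delta_1,\dots,\Delta_n\mid\SSS_0)&=\dent(\Delta_1,\dots,\Delta_n\mid\SSS_0)-n\dent_0=n\II+o(n).\label{rate2}
\end{align}
For \eqref{rate1}, condition on $\OO_{m,0}$ and let $m\to-\infty$.

Given $\SSS_0$, the change of variables from $(\Delta_k)$ to $(G_k\xi_k)$ preserves the product of the Haar measures. Comparing with the density $\psi$ translated to the centre of the cell, we get $\dent(G_k\xi_k\mid[G_k])\le\dent_0+M$. So the left side of \eqref{rate2} is at most $H([G_1],\dots,[G_n]\mid\F_0)+nM$. By Lemma~\ref{lem:cells}, for $\ell$ large,
\begin{equation}\label{upper}
 \II\le\ell(\beta+\eps)<\ell(1+c)\chi .
\end{equation}

We shall distinguish two cases, according to whether $\xi_0$ is measurable with respect to
\[
 \mathcal B_0=\OO_0\vee\F_0 .
\]

\begin{lemma}\label{lem:determined}
If $\xi_0$ is $\mathcal B_0$-measurable, then $\II\ge\ell\cu$.
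\end{lemma}

\begin{proof}
Let $n'=C_1n$, with $C_1$ a large integer, and let $X=(\alpha_k,\Delta_k)_{n<k\le n'}$. Expand $I(W_n;X\mid\OO_{0,n})$ by the chain rule. The $\sigma$-algebra $\OO_{0,n}$, the word $W_n$ and the variables of $X$ up to index $k$ generate $\SSS_k$. Also $\OO_k\subset\OO_{0,k}$. So the contribution of the index $k+1$ is at most
\[
 \bigl(H(\alpha_{k+1}\mid\alpha_{n+1},\dots,\alpha_k)-\ell\cu\bigr)
 +\bigl(\dent(\Delta_{k+1}\mid\OO_k,\alpha_{n+1},\dots,\alpha_{k+1})-\dent_0\bigr).
\]
Both terms depend only on $k-n$. As $k-n\to\infty$, the first tends to zero. The second tends to $\dent(\Delta_1\mid\OO_0\vee\F_1)-\dent_0$, which is zero because $\xi_0^{-1}g_1$ is measurable with respect to $\OO_0\vee\F_1$. Hence $I(W_n;X\mid\OO_{0,n})=o(n)$.

Take $J$ copies $X^i$ that are conditionally independent given $\SSS_n$. The $\sigma$-algebra $\mathcal D_n$ generated by them and $\OO_{0,n}$ determines the point $G_{n'}\xi_{n'}(0)$ of each copy. With probability tending to one, this point is within $\vartheta^{n'\ell/2}$ of the corresponding $Z_0$, by \eqref{lip}. So Lemma~\ref{lem:separation} applies if $C_1$ is large. With \eqref{subadd} we obtain
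\[
 H(W_n\mid\OO_{0,n})\le J\,I(W_n;X\mid\OO_{0,n})+H(W_n\mid\mathcal D_n)=o(n).
\]
By \eqref{rate2}, the left side equals $n(\ell\cu-\II)+o(n)$.
\end{proof}

\subsection{Additional invariance}

Let $\zeta=\xi_0^{-1}Z_0\in\R^2$, and let $\Pi$ be the conditional law of $\zeta$ given $\OO_0$. Let $\mathfrak n$ be the Lie algebra of the unipotent subgroup $\{\lambda=\kappa=1\}$. It consists of the vector fields $t\,\partial_y+P(y)\,\partial_v$ with $\deg P<D$.

\begin{lemma}\label{lem:invariance}
If $\xi_0$ is not $\mathcal B_0$-measurable, then almost surely there are a non-zero $X\in\mathfrak n$ and a constant $C$ such that $(\exp sX)_*\Pi\le e^{C|s|}\Pi$ for all $s\in\R$.
\end{lemma}

\begin{proof}
Let $\omega$ and $\omega'$ be conditionally independent given $\mathcal B_0$. They have the same $\Pi$, the same $\F_0$-data, and the same $g_j$ and $\Delta_j$ for $j\le0$. Put $\eta_j=\xi_j'\xi_j^{-1}$ and $u_j=\xi_j^{-1}\xi_j'$. These lie in $G^0$, and $\Delta_j=\Delta_j'$ gives
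\begin{equation}\label{conj}
 \eta_{j-1}=g_j\eta_jg_j^{-1},\qquad u_{j-1}\Delta_j=\Delta_ju_j\qquad(j\le0).
\end{equation}

\emph{Step 1: the two noises are asymptotic as $j\to-\infty$.} By \eqref{conj}, $\lambda(\eta_j)$ and $\kappa(\eta_j)$ do not depend on $j$. The law of large numbers for $\log\lambda$ and $\log\kappa$, applied to both noises, shows that they equal one. So $\eta_0=\exp X_0$ with $X_0\in\mathfrak n$, and $\eta_j=\exp(T_jX_0)$, where $T_j=\Ad(g_{j+1}\cdots g_0)$.

In the basis $\partial_y$, $y^i\partial_v$ this cocycle is triangular. Its Lyapunov exponents are $-\ell\chi$ and $\ell e_i$, $0\le i<D$, and at most one of them is zero. Let $E^-\subset E^{\le}$ be the Oseledets subspaces of vectors with negative and with non-positive exponent. Almost surely $d(1,\xi_j)$ and $d(1,\xi_j')$ are $o(|j|)$. In the faithful representation of $G$ on the span of $1,y,\dots,y^{D-1},v$, norms grow at most exponentially with the distance. Hence $\norm{T_jX_0}\le e^{o(|j|)}$, that is, $X_0\in E^{\le}$.

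Suppose that zero is an exponent. Atkinson's theorem \cite{Atkinson} states that the ergodic sums $S_n$ of an integrable function with mean zero satisfy $\liminf|S_n|=0$. We apply it to the logarithm of the expansion along the Oseledets line of exponent zero. It gives times $j_i\to-\infty$ along which $T_j|_{E^{\le}}$ converges to a linear map $T$ with kernel $E^-$. These times can be chosen $\F_0$-measurably. Then the empirical distributions of both $(\xi_{j_i})$ and $(\xi_{j_i}')$ converge to $\psi$. Since $\eta_{j_i}\to\exp(TX_0)$, the density $\psi$ is invariant under left multiplication by $\exp(TX_0)$. It has a unique maximum, so $TX_0=0$.

Thus $X_0\in E^-$ in all cases. We have $u_j=\exp(\Ad(\xi_j^{-1})T_jX_0)$ and $\norm{\Ad(\xi_j^{-1})}\le e^{o(|j|)}$. It follows that
\begin{equation}\label{summable}
 S:=\sum_{j\le0}d(1,u_j)\le C(\omega)\norm{\log u_0},
\end{equation}
where $C(\omega)<\infty$ does not depend on $\omega'$.

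\emph{Step 2: $\Pi$ is almost invariant under $u_0$.} Let $\Pi_m$ be the conditional law of $\zeta$ given $\OO_{m,0}$. By reverse martingale convergence, $\Pi_m\to\Pi$ weakly as $m\to-\infty$, almost surely. For a sequence $b$ with the same $\F_m$-data as $a$, put
\[
 \xi_j(b)=\bigl(g_{m+1}(b)\cdots g_j(b)\bigr)^{-1}\xi_m\Delta_{m+1}\cdots\Delta_j\qquad(m<j\le0).
\]
Bayes' formula reads
\[
 \int\varphi\,d\Pi_m=
 \frac{\int\varphi\bigl(\xi_0(b)^{-1}Z_0(b)\bigr)\prod_j\psi(\xi_j(b))\,d\PP(b\mid\F_m)}
      {\int\prod_j\psi(\xi_j(b))\,d\PP(b\mid\F_m)} .
\]
In the formula for $\omega'$, the only change is that $\xi_m$ becomes $\xi_mu_m$. By \eqref{conj}, this replaces $\xi_j(b)$ by $\xi_j(b)u_j$, \emph{with the same $u_j$ for all $b$}. By \eqref{loglip}, the products change by a factor between $e^{-MS}$ and $e^{MS}$. So $(u_0)_*\Pi_m(\omega')$ and $\Pi_m(\omega)$ agree within a factor $e^{2MS}$. In the limit,
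\begin{equation}\label{quasi}
 e^{-2MS}\,\Pi\le(u_0)_*\Pi\le e^{2MS}\,\Pi .
\end{equation}

\emph{Step 3: $u_0$ can be arbitrarily small.} Let $\mathcal B_j=\OO_j\vee\F_j$. Let $r_j(\omega)\in[0,\infty]$ be the distance from $\xi_j$ to the rest of the support of its conditional law given $\mathcal B_j$. This is a stationary sequence. For $j\le0$ we have $\mathcal B_j\subset\mathcal B_0$, so $\xi_j$ and $\xi_j'$ lie in the same support.

By assumption, $\xi_0'\ne\xi_0$ with positive probability. On this event $u_j\ne1$ for all $j\le0$, and $r_j\le d(1,u_j)\to0$. By ergodicity, $r_0=0$ almost surely. So for almost every $\omega$, the relations \eqref{summable} and \eqref{quasi} hold for a sequence of elements $u_0\ne1$ that tends to $1$.

Let $X$ be a limit point of $\log u_0/\norm{\log u_0}$. Apply \eqref{quasi} repeatedly, to the power of $u_0$ whose exponent is the integer part of $s/\norm{\log u_0}$. By \eqref{summable}, the limit is the required inequality.
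\end{proof}

\begin{lemma}\label{lem:undetermined}
If $\xi_0$ is not $\mathcal B_0$-measurable, then $\II\ge\ell(1+c)\chi$.
\end{lemma}

\begin{proof}
Since $\OO_0\subset\SSS_0$, the measure $\Pi$ is an average of measures $(\xi_0^{-1})_*\theta_a$. So it vanishes on vertical lines, and it has the property in Lemma~\ref{lem:frostman} for every non-constant $\Psi\in\QQ$.

Let $X=t\,\partial_y+P\,\partial_v$ be given by Lemma~\ref{lem:invariance}. Its flow preserves the non-constant function $\Psi=tv-\int P\,dy\in\QQ$, and $X(z)\ne0$ for $\Pi$-almost every $z$. For such a $z$ and small $\delta$, the flow moves $B(z,\delta)$ to at least $1/(C\delta)$ disjoint positions in bounded time. Each has measure at least $\Pi(B(z,\delta))/C$. Therefore
\[
 \Pi(B(z,\delta))\le C\delta\,(\Psi_*\Pi)\bigl(B(\Psi(z),C\delta)\bigr).
\]
The lower local dimension of $\Psi_*\Pi$ is at least $c$ almost everywhere. So that of $\Pi$ is at least $1+c$. Let $\zeta_n$ be the square that contains $\zeta$ in the grid of mesh $e^{-n\ell\chi}$. By Fatou's lemma,
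\[
 H(\zeta_n\mid\OO_0)\ge n\ell(1+c)\chi-o(n).
\]

For the opposite estimate, note that $\zeta_n$ is a function of $\xi_0$ and $a$. So \eqref{rate1} gives $I(\zeta_n;\Delta_1,\dots,\Delta_n\mid\OO_0)\le n\II$. By \eqref{lip}, the points
\[
 \Delta_1\cdots\Delta_n(0)=\xi_0^{-1}G_n\xi_n(0)\qquad\text{and}\qquad\zeta=\xi_0^{-1}G_nZ_n
\]
are within $e^{-n\ell\chi+o(n)}$ of each other, with probability tending to one. Also $H(\zeta_0)<\infty$, since $\log^+|\zeta|\le C(1+d(1,\xi_0))$. Conditioning on $\zeta_0$ and using Fano's inequality, we get $H(\zeta_n\mid\Delta_1,\dots,\Delta_n)=o(n)$. Hence $H(\zeta_n\mid\OO_0)\le n\II+o(n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:nondeg}]
By \eqref{upper} and Lemma~\ref{lem:undetermined}, $\xi_0$ is $\mathcal B_0$-measurable. Lemma~\ref{lem:determined} and \eqref{upper} then give $\cu\le\beta+\eps$, that is, $\hf\le\eps$. Since $\eps$ can be arbitrarily small, $\hf=0$.
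\end{proof}

This completes the proof of Theorem~\ref{the:main}.

\end{document}
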